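\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Nonvanishing Orbits and Invariant Subspaces of a Power Bounded Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the invariant subspace problem for power bounded operators
$T$ on complex Banach spaces that have an orbit not tending to zero.
If $T$ is not a scalar, then $T^*$ always has a nontrivial
hyperinvariant subspace; hence so does $T$ when the space is
reflexive. Without reflexivity the answer is negative: we construct a
contraction which has no nontrivial closed invariant subspace,
although none of its nonzero orbits tends to zero.
\end{abstract}

\maketitle

\section*{Introduction}

All spaces are complex, and all subspaces are closed. The letter $T$
denotes an operator on a Banach space $X$ with
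$\sup_n\|T^n\|<\infty$. We write $X_0=\{x\in X\mid T^nx\to0\}$, and
$\Gamma$ is the unit circle with normalized Lebesgue measure
$d\omega$.

{\bf Definition 1}. A subspace is {\it hyperinvariant} for $T$ if it
is invariant under every operator commuting with $T$. It is
{\it nontrivial} if it differs from $0$ and $X$.

Storozhuk \cite{St} showed that $X_0\ne X$ exactly when $T$ has
{\it slow vectors}: for each $\eps>0$ there are $x\in X$ and
$\lambda\in\Gamma$ with $\|Tx-\lambda x\|<\eps$ and
$\|T^nx\|>1-\eps$ for all $n$. Such a vector spans an almost invariant
line that survives all iterations. Behind this theorem stands an old
question about exact invariance:
$$
\text{\it If $X_0\ne X$ and $\dim X>1$, must $T$ have a nontrivial
invariant subspace?}
$$
Since $X_0$ is hyperinvariant, the case at issue is $X_0=0$, that is,
the class $C_{1\cdot}$.

{\bf Definition 2}. A {\it trajectory} of an operator $S$ is a bounded
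sequence $(x_n)_{n\in\mathbb Z}$ with $Sx_n=x_{n+1}$ and $x_0\ne0$. It
{\it decays} if $\|x_n\|\to0$ as $n\to+\infty$.

{\bf Example}. Let $T$ be the right shift on the space of sequences
with $(v_nx_n)\in l_p(\mathbb Z)$, where $1\le p<\infty$, the weight
$v_n$ is nonincreasing, and $v_n=1$ for $n\ge0$. Then $X_0=0$, and the
coordinate functionals form a trajectory of $T^*$. It decays if $v$ is
unbounded, and the decay can be arbitrarily slow and irregular.

The answer to the question is known to be positive for isometries
\cite{Go}. It is also positive when neither $T^n$ nor $T^{*n}$ tends
strongly to zero and $X$ is a Hilbert space \cite{NF} or a reflexive
space \cite{CF}. The difficulty lies in decaying trajectories. The
theorems of Beauzamy \cite{Be}, Atzmon \cite{At}, and Kellay \cite{Kl}
assume growth conditions on orbits. Esterle \cite{Es} treated shifts as
in the Example, with $p=2$, by means of singular inner functions.
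Ambrozie and M\"uller \cite{AM} found an invariant subspace of $T^*$
when $T$ is polynomially bounded and its spectrum contains $\Gamma$.
For Hilbert space contractions with $X_0\ne X$, recent preprints give a
hyperinvariant subspace in the nonscalar subnormal case \cite{Ga} and
an invariant subspace in general \cite[Corollary~4]{Ke}.

Some hypothesis on $T$ is needed. Operators without nontrivial
invariant subspaces were constructed by Enflo \cite{En} and Read
\cite{Re}, and such operators have recently been found on Hilbert space
and on reflexive $L^p$ spaces; see \cite{H1,H2}. Of course, these
examples become power bounded after multiplication by a small scalar,
but then $X_0=X$.

We answer the question both for reflexive and for general spaces.

In Section~2 we prove that if $X_0\ne X$ and $T$ is not a scalar, then
$T^*$ has a nontrivial hyperinvariant subspace, whatever the space $X$
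(Theorem~2.2). So {\it the answer is positive in every reflexive
space}, even for hyperinvariant subspaces and for one-parameter
semigroups (Corollary~2.3). Nothing is assumed about the spectrum,
about rates of decay, or about a functional calculus. The proof rests
on a theorem on zero divisors for the Wiener algebra, which occupies
Section~1.

In Section~3 we show that {\it the answer is negative in general}:
there is a contraction with $X_0=0$ and without nontrivial invariant
subspaces (Theorem~3.1). This operator has slow vectors, and every one
of them, if nonzero, is cyclic.

The space in Theorem~3.1 is a quotient of $l_1$ built for the purpose.
We do not know whether such a contraction exists on $l_1$ itself or on
a space with separable dual.

\section{Zero Divisors for the Wiener Algebra}

Let $A$ be the algebra of functions $u=\sum_{n\in\mathbb Z}u_nz^n$ on
$\Gamma$ with $\|u\|_A=\sum|u_n|<\infty$, and let $A^+$ be its
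subalgebra of power series. We use the classical results of Wiener and
Ditkin (see \cite{Ka}). A proper closed ideal of $A$ has a common zero.
A function in $A$ vanishing at $\lambda$ agrees near $\lambda$ with
functions of arbitrarily small norm. A closed ideal whose only common
zero is $\lambda$ contains $z-\lambda$.

For closed $E\subset\Gamma$, let $\|u\|_E$ be the infimum of the norms
of the functions in $A$ that equal $u$ on $E$. Clearly,
$$
\|uv\|_A\le\|u\|_E\|v\|_A\quad\text{if $v=0$ outside $E$}.\eqno(1.1)
$$

Let $(w_n)_{n\in\mathbb Z}$ be nonincreasing, with $0<w_n\le1$. Denote
by $l_1(w)$ the space of formal series $c=\sum_{n\in\mathbb Z}c_nz^n$
with $\|c\|_w=\sum|c_n|w_n<\infty$. It contains $A$, and
$\|fc\|_w\le\|f\|_A\|c\|_w$ for $f\in A^+$.

\medskip
{\bf Theorem 1.1}. {\it Suppose that $w_n\to0$ as $n\to+\infty$, and
let $\delta>0$. There exist $f\in A^+$ and $c\in l_1(w)$ such that}
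$$
fc=0,\qquad \|f-1\|_w<\delta,\qquad \|c-1\|_w<\delta .
$$

{\it Proof}. As in \cite{Es}, we exploit the difference between the
Taylor series of $1/U$ and the boundary function $\overline U$ for a
singular inner function $U$. Here $U$ has to be adapted to an arbitrary
weight, and all products have to remain in $A$. In (a) we define
functions $U_n$ that stand in for $U$; in (b) we find a factor that
makes them converge in $A$; in (c) we construct $f$ and $c$.

Fix a closed arc $J$ with $1$ in its interior and $v\in A$ such that
$v=1-z$ on $J$ and $\|v\|_A\le1/16$. Fix a smooth function $b\ge0$ with
mean $1$ and support in $J$. Put $h=2\sum_{n>0}b_nz^n$. Then $h$ is
smooth, $h(0)=0$, and $\operatorname{Re}h=b-1$ on $\Gamma$.

We use a parameter $\tau\ge1$ and positive integers $k_1,k_2,\dots$
The only conditions on $k_{n+1}$, imposed in (b) and (c), are lower
bounds depending on the earlier choices.

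\medskip
(a) Put $y_n=z^{k_n}$, $\beta_0=1$, $E_0=\Gamma$, and
$$
\beta_n=b(y_1)\cdots b(y_n),\qquad
E_n=\{z\in\Gamma\mid y_1,\dots,y_n\in J\},
$$
$$
P_n=1+\sum_{j=0}^{n-1}\beta_j\,h(y_{j+1}),\qquad U_n=e^{-\tau P_n}.
$$
The real part of the sum telescopes: $\operatorname{Re}P_n=\beta_n$.
Therefore
$$
U_{n+1}=U_n\quad\text{and}\quad|U_n|=1\quad\text{outside }E_n.
\eqno(1.2)
$$
We claim that, with $C$ depending only on $b$,
$$
\|U_n\|_A\le\tau^ne^{Cn^2}.\eqno(1.3)
$$
Regard $y_1,\dots,y_n$ as independent variables, so that $U_n$ comes
from a function $\Phi=e^{-\tau P}$ on $\Gamma^n$ with $|\Phi|\le1$. For
$S\subset\{1,\dots,n\}$, let $\partial_S$ be the product of the angular
derivatives $\partial_j$, $j\in S$. Since
$\sum_{l\in\mathbb Z}(1+l^2)^{-1}<4$, the Cauchy--Schwarz inequality
and Parseval's identity give
$$
\|U_n\|_A\le\sum|\widehat\Phi|
\le2^n\Bigl\|\prod_{j=1}^n(1+\partial_j)\Phi\Bigr\|_{L^2}
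\le4^n\max_S\|\partial_S\Phi\|_\infty .
$$
If $B\ge1$ bounds $b$, $h$, and their first derivatives, then
$|\partial_SP|\le nB^n$ for $S\ne\emptyset$. The quotient
$\partial_S\Phi/\Phi$ is a sum, over at most $n^n$ partitions of $S$,
of products of at most $n$ factors $-\tau\partial_{S'}P$. Hence
$|\partial_S\Phi|\le n^n(\tau nB^n)^n$, which proves (1.3).

\medskip
(b) This step is a quantitative form of the classical construction of
functions in $A^+$ that vanish on a Dirichlet set. Put
$\delta_n=32\cdot16^{-2^n}$. We construct polynomials $g_n\in A^+$ with
$g_n(0)=1$ and $\|g_n\|_{E_n}<\delta_n$, starting from $g_0=1$.

Given $g_n$, put $N=2^n$ and take $u\in A$ with $u=g_n$ on $E_n$ and
$\|u\|_A<\delta_n$. Let $p$ be a partial Fourier sum of $u$ with
$\|u-p\|_A<(\delta_n-\|u\|_A)16^{-N}$. For $k_{n+1}>\deg p$, the
polynomial
$$
g_{n+1}=g_n+p\bigl((1-y_{n+1})^N-1\bigr)
$$
belongs to $A^+$ and equals $1$ at zero. On $E_{n+1}$ it coincides with
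$u-p+p\,v(y_{n+1})^N$, whose norm is less than
$\delta_n16^{-N}=\delta_{n+1}$. Moreover,
$\|g_{n+1}-g_n\|_A\le2^N\delta_n=32\cdot8^{-2^n}$. Thus $g_n\to g$ in
$A^+$, where
$$
g(0)=1,\qquad\|g\|_{E_n}\le100\cdot8^{-2^n}\quad(n\ge0).\eqno(1.4)
$$

By (1.1)--(1.4), the sequences $gU_n$ and $g\overline U_n$ converge in
$A$, say to $F$ and $F_*$, and $g(1-|U_n|^2)\to0$ in $A$. Consequently,
$$
FF_*=g^2,\qquad
\|F_*\|_A\le100+200\sum_{n\ge0}8^{-2^n}e^{C(n+1)^2}\tau^{n+1}.
$$
The last bound does not depend on the $k_n$. It is $o(e^\tau)$ as
$\tau\to\infty$, because the coefficient of $\tau^n$ is $o(1/n!)$. We
may therefore fix $\tau$ at the outset so that
$$
e^{2\|h\|_A-\tau}\|F_*\|_A<\delta/2.\eqno(1.5)
$$

\medskip
(c) Before choosing $k_{n+1}$, take a trigonometric polynomial $\mu_n$
with $\|\mu_n-\beta_n\|_A\le2^{-n}/\tau$. For $k_{n+1}>\deg\mu_n$, the
function $D_n=\tau\mu_nh(y_{n+1})$ lies in $A^+$ and vanishes at zero.
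Put $G_n=\exp(D_0+\dots+D_{n-1})$. The difference
$G_{n+1}-G_n=G_n(e^{D_n}-1)$ is bounded in $A$ independently of
$k_{n+1}$, and it is divisible in $A^+$ by $z^{k_{n+1}-\deg\mu_n}$.
Since $w_l\to0$, a large $k_{n+1}$ ensures
$\|G_{n+1}-G_n\|_w\le2^{-n}$. Then $G_n$ converges in $l_1(w)$ to a
power series $G$ with constant term $1$.

The functions $R_n=\tau\sum_{j<n}(\beta_j-\mu_j)h(y_{j+1})$ converge in
$A$ to some $R$ with $\|R\|_A\le2\|h\|_A$, and
$G_n^{-1}=e^{\tau+R_n}U_n$. Hence $gG_n^{-1}$ converges in $A^+$ to
$f=e^{\tau+R}F$. It follows that $f(0)=1$ and $fG=g$. Put
$\psi=e^{-\tau-R}F_*\in A$ and $c=gG-\psi$. Then
$$
fc=g^2-FF_*=0,
$$
and $\|\psi\|_A<\delta/2$ by (1.5).

Finally, replace $z$ by $z^l$ in $f$ and $c$. This preserves the
identity $fc=0$ and the norm $\|\psi\|_A$. By dominated convergence,
$f(z^l)$ and $(gG)(z^l)$ tend to $1$ in $l_1(w)$ as $l\to\infty$. A
large $l$ gives the required pair. \qed

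\section{Hyperinvariant Subspaces in the Reflexive Case}

The first lemma is standard.

\medskip
{\bf Lemma 2.1}. {\it If $x\notin X_0$, then $T^*$ has a trajectory
$(\varphi_n)$ with $\varphi_0(x)\ne0$.}

{\it Proof}. Power boundedness gives $\inf_l\|T^lx\|>0$. Choose
norm-one functionals $\psi_l$ with $\psi_l(T^lx)=\|T^lx\|$, and let
$\varphi_n$ be the weak$^*$ limit of $T^{*(l+n)}\psi_l$ as $l\to\infty$
along a fixed free ultrafilter. \qed

\medskip
{\bf Theorem 2.2}. {\it Let $X$ be any Banach space. Suppose that $T$
is power bounded, $T$ is not a scalar, and $X_0\ne X$. Then $T^*$ has a
nontrivial hyperinvariant subspace.

If $T^*$ has a decaying trajectory, then there is $f\in A^+$ such that
the closure of $f(T)X$ is a nontrivial hyperinvariant subspace of $T$
itself.}

{\it Proof}. By Lemma~2.1, $T^*$ has trajectories. Let $(\varphi_n)$ be
one, normalized so that $\|\varphi_n\|\le1$. Write
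$\varphi[c]=\sum c_n\varphi_n$.

\medskip
(a) Suppose that the trajectory decays. Choose a weight as in
Theorem~1.1 with $w_n\ge\|\varphi_n\|$. Then $c\mapsto\varphi[c]$ is a
contraction from $l_1(w)$ to $X^*$, and
$\varphi[fc]=f(T^*)\varphi[c]$ for $f\in A^+$. Take $f$ and $c$ from
Theorem~1.1 with $\delta=\|\varphi_0\|$. We obtain
$$
\varphi[c]\ne0,\qquad f(T^*)\varphi[c]=0,\qquad
f(T^*)\varphi_0=\varphi[f]\ne0 .
$$
So $\ker f(T^*)$ and the closure of $f(T)X$ are nontrivial. They are
hyperinvariant for $T^*$ and $T$, respectively.

\medskip
(b) If the trajectory does not decay, the classical argument applies
(cf.\ \cite{Go,CF}). Lemma~2.1, applied to $T^*$ and $\varphi_0$, gives
a trajectory $(\xi_n)$ of $T^{**}$ with $\xi_0(\varphi_0)\ne0$. If $S$
commutes with $T^*$, then $\xi_l(S\varphi_n)$ depends only on $l+n$.
Hence, with $\xi[h]=\sum h_n\xi_n$,
$$
\xi[h](S\varphi[g])=\xi_0(S\varphi[gh])\qquad(g,h\in A).\eqno(2.1)
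$$
The set $\mathcal I=\{g\in A\mid\xi_0(\varphi[gh])=0\ \forall h\in A\}$
is a proper closed ideal. By (2.1), $\varphi[g]\ne0$ and $\xi[g]\ne0$
whenever $g\notin\mathcal I$.

If $\mathcal I$ has two distinct common zeros, choose
$g,h\notin\mathcal I$ with $gh=0$. The closed span of the vectors
$S\varphi[g]$, where $S$ commutes with $T^*$, is nonzero and
hyperinvariant. It is annihilated by $\xi[h]\ne0$.

Otherwise $z-\lambda\in\mathcal I$ for some $\lambda\in\Gamma$, and so
$\xi_n(\varphi_0)=\lambda^n\xi_0(\varphi_0)$. A weak$^*$ cluster point
of the means $\frac1N\sum_{n=1}^N\lambda^{-n}\xi_n$ is then a nonzero
eigenvector of $T^{**}$ for $\lambda$. Thus the range of $T^*-\lambda$
is not dense. It is nonzero, and its closure is the required subspace.
\qed

\medskip
{\bf Corollary 2.3}. {\it Let $X$ be reflexive. A nonscalar power
bounded operator $T$ on $X$ has a nontrivial hyperinvariant subspace
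unless both $T^n$ and $T^{*n}$ tend strongly to zero. If a bounded
semigroup $(T_t)_{t\ge0}$ on $X$, with $T_0=I$, does not consist of
scalars and has an orbit not tending to zero, then some nontrivial
subspace is invariant under all operators commuting with the
semigroup.}

{\it Proof}. In a reflexive space, annihilators match the
hyperinvariant subspaces of $T$ with those of $T^*$. Apply Theorem~2.2
to $T$ or to $T^*$. For a semigroup, apply the first assertion to a
nonscalar $T_s$. \qed

\section{A Counterexample in the Nonreflexive Case}

{\bf Theorem 3.1}. {\it There exist an infinite-dimensional separable
Banach space $X$ and an operator $T$ on $X$, $\|T\|\le1$, such that $T$
has no nontrivial invariant subspace and $\inf_n\|T^nx\|>0$ for every
$x\ne0$.}

\medskip
Two ideas are taken from Enflo \cite{En}. The first is to adjoin
approximate inverses $t_m$ of vectors $q_m$, with one bound on
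$\|t_m\|$ for a whole class of vectors. The second is to control the
resulting norm by an inequality for products of polynomials. We
organize the construction around a sequence of seminorms. They are
integrals over circles $|z|=r$, and the estimates are uniform as
$r\to1$. This uniformity keeps the orbits away from zero.

For a polynomial $F$, let $|F|$ be the sum of the moduli of its
coefficients, and let $|F|_d$ be the same sum over the monomials of
degree at most $d$. Enflo's inequality \cite{En,BBEM} states that
$$
|PQ|\ge\lambda(u,v)\,|P|\,|Q|
$$
for homogeneous polynomials of degrees $u$ and $v$, where
$\lambda(u,v)>0$ does not depend on the number of variables.

\medskip
{\bf Lemma 3.2}. {\it Given $d\ge0$ and $\eta,C,\delta>0$, there is
$C'$ such that, for polynomials $B,Q$ in any number of variables with
$|Q|_d\ge\eta$ and $|Q|_{2d}\le C$,}
$$
|B|_d\le C'|BQ|_{2d}+\delta|B|_{2d}.
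$$

{\it Proof}. Otherwise there are $B_n$ and $Q_n$, with $Q_n$ as in the
statement, such that $|B_n|_{2d}=1$, $|B_n|_d>\delta$, and
$|B_nQ_n|_{2d}\to0$. Pass to a subsequence along which the norms of all
homogeneous parts of degree at most $2d$ converge. Let $u,v\le d$ be
the least degrees with a nonzero limit for $B_n$ and $Q_n$,
respectively. The part of $B_nQ_n$ of degree $u+v$ differs by $o(1)$
from the product of these two parts. This contradicts Enflo's
inequality. \qed

\medskip
The next lemma allows us to replace a variable by a function of $z$.

\medskip
{\bf Lemma 3.3}. {\it Given $d\ge0$ and $\delta>0$, there are
$\theta\in A^+$ with $\|\theta\|_\infty\le1/2$, a number $r_*<1$, and a
constant $C$ such that, for $r_*\le r\le1$ and every finitely supported
sequence $(F_l)_{l\ge0}$ in $A^+$,}
$$
\sum_{l\le d}\int_\Gamma|F_l(r\omega)|\,d\omega\le
C\int_\Gamma\Bigl|\sum_l(F_l\theta^l)(r\omega)\Bigr|\,d\omega
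+\delta\sum_l\|F_l\|_A .
$$

{\it Proof}. Put $u=\bigl(\frac{2z-1}{2-z}\bigr)^n$ and $\theta=u/2$.
Let $\gamma$ be the supremum of the moduli of the Fourier coefficients
of all $u^l$, $l\ne0$. The argument of $\frac{2z-1}{2-z}$ on $\Gamma$
has a second derivative with only two zeros. By van der Corput's lemma,
$\gamma\to0$ as $n\to\infty$.

Put $S=\sum\|F_l\|_A$ and $H=\sum F_l\theta^l$. Multiplying $H$ by
$u^{-l}$, we see that all Fourier coefficients of $F_l$ are at most
$2^l(\|H\|_{L^1}+\gamma S)$ in modulus. By Parseval's identity, for
$l\le d$ and any $\alpha>0$,
$$
\|F_l\|_{L^1}\le\bigl(2^d(\|H\|_{L^1}+\gamma S)S\bigr)^{1/2}
\le\alpha S+2^d\alpha^{-1}(\|H\|_{L^1}+\gamma S).
$$
Choosing first $\alpha$ and then $n$, we obtain the assertion for $r=1$
with $\delta/2$. Apply it to the functions $F_l(rz)$. Since
$|\theta(r\omega)^l-\theta(\omega)^l|\le
|\theta(r\omega)-\theta(\omega)|$, the assertion follows for all $r$
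close to $1$. \qed

\medskip
We now describe the construction. Split the positive integers into
infinite {\it classes} $I_1,I_2,\dots$ with $\min I_k\ge k$, and write
$\kappa(m)=k$ for $m\in I_k$. Choose integers $a_m\ge1$ that are
constant on each $I_k$ and at most $k$ there, so that every positive
integer is the value on infinitely many classes.

Let $\mathcal R=\mathbb C[z,t_1,t_2,\dots]$, and let $\F$ be the free
$\mathcal R$-module with basis $e_0,e_1,\dots$ Given numbers $M_k\ge1$,
equip $\F$ with the weighted $l_1$-norm in which
$$
\Bigl\|z^n\prod_i t_i^{n_i}e_m\Bigr\|=\prod_iM_{\kappa(i)}^{n_i}.
$$
The unweighted norm is still denoted by $|\cdot|$. Consider vectors
$$
q_m\in\mathcal Re_0+\dots+\mathcal Re_{m-1},\qquad
\|q_m\|\le1\qquad(m\ge1),\eqno(3.1)
$$
and functions $\theta_m\in A^+$ with $\|\theta_m\|_\infty\le1/2$. The
operator $T$ will be multiplication by $z$ on a quotient of the
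completion of $\F$ in which
$$
t_mq_m=e_0+e_m/a_m,\qquad t_m=\theta_m(z).
$$

For $k\ge0$, we eliminate the generators of the first $k$ classes.
Define an $\mathcal R$-linear map $L_k:\F\to\F$ recursively by
$L_ke_0=e_0$ and
$$
L_ke_m=a_m(t_mL_kq_m-e_0)\ \ \text{if }\kappa(m)\le k,\qquad
L_ke_m=e_m\ \ \text{if }\kappa(m)>k.
$$
Let $B_{k,m}(x)\in\mathcal R$ be the coefficient of $e_m$ in $L_kx$.
For $i\ge1$ put
$$
\rho_{i,k}(x)=B_{k,0}(x)-\sum_{\kappa(m)>k,\ a_m\le i}a_mB_{k,m}(x).
$$
Induction on the generators gives $L_{k+1}L_k=L_{k+1}$. Therefore, if
$a$ is the value of $a_m$ on $I_{k+1}$,
$$
L_{k+1}x=L_kx+\sum_{m\in I_{k+1}}B_{k,m}(x)
\bigl(at_mL_{k+1}q_m-ae_0-e_m\bigr),\eqno(3.2)
$$
$$
\rho_{i,k+1}(x)=\rho_{i,k}(x)+a\sum_{m\in I_{k+1}}B_{k,m}(x)
\bigl(t_m\rho_{i,k+1}(q_m)-\mathbf 1_{i<a}\bigr).\eqno(3.3)
$$

Let $\Pi_s$ delete all monomials containing at least $s$ distinct
variables $t_m$. Let $\|\cdot\|_{(k)}$ be the norm obtained by replacing
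$M_1,\dots,M_k$ by $1$. Then
$$
\|\Pi_sL_kx\|_{(k)}\le(2k+1)^s\|x\|.\eqno(3.4)
$$
Indeed, let $\Lambda$ be the $\mathcal R$-linear map that sends $e_m$
to $a_m(t_mq_m-e_0)$ when $\kappa(m)\le k$ and fixes the other
generators. Its norm for $\|\cdot\|_{(k)}$ is at most $2k+1$, and
$L_k\Lambda=L_k$. By (3.1) and induction on $s$, each monomial of
$\Lambda^sx$ with a generator $e_m$ of class at most $k$ contains $s$
distinct variables with indices greater than $m$. The other monomials
are fixed by $L_k$. Hence $\Pi_sL_kx=\Pi_s\Lambda^sx$, and (3.4)
follows.

For $F\in\mathcal R$ and $|\zeta|\le1$, let $F_{k,\zeta}$ be the
polynomial obtained by the substitution
$$
z=\zeta,\qquad t_m=\theta_m(\zeta)\ \ (m\le k),\qquad
t_m=0\ \ (\kappa(m)>k).
$$
These rules do not conflict, since $\kappa(m)\le m$. Put $d_k=2^k-1$ and
$$
\nu_k^r(F)=\int_\Gamma|F_{k,r\omega}|_{d_k}\,d\omega .
$$
The function $\zeta\mapsto|F_{k,\zeta}|_{d_k}$ is a finite sum of moduli
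of functions in $A^+$. So it is subharmonic, as is its logarithm. In
particular, $\nu_k^r(F)$ is nondecreasing in $r$.

Given numbers $K_k\ge1$, define seminorms on $\F$ by
$$
p^r_{j,k}(x)=K_k\sum_{i=j}^{k+1}\nu_k^r(\rho_{i,k}(x))\quad(j\ge1),
\qquad
b^r_{k,m}(x)=K_k\nu_k^r(B_{k,m}(x))\quad(\kappa(m)>k).
$$
By (3.4), $p^r_{j,k}$ and $\sum_mb^r_{k,m}$ are continuous. Given also
radii $r_k<1$, call the sequence $(q_m)$ {\it admissible} if it
satisfies (3.1) and
$$
p^{r_k}_{a_m,k}(q_m)\ge1\qquad(k\ge0,\ m\in I_{k+1}).\eqno(3.5)
$$
Put $\eps_k=2^{-k-3}$.

\medskip
{\bf Lemma 3.4}. {\it The parameters $M_k,\theta_k,K_k,r_k$ can be
chosen, with $K_0=1$ and $r_k\uparrow1$, so that the following hold for
every admissible sequence, all $k\ge0$, $x\in\F$, and
$r_{k+1}\le r\le1$:}
\begin{itemize}
\item[(i)] $\sum_{m\in I_{k+1}}b^r_{k,m}(x)\le
p^r_{a,k+1}(x)+\eps_k\|x\|$, {\it where $a=a_m$ for $m\in I_{k+1}$};
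\item[(ii)] $p^r_{j,k}(x)\le\frac12p^r_{j,k+1}(x)+\eps_k\|x\|$
{\it for all} $j\ge1$;
\item[(iii)] $\sum_{m\in S}b^r_{k,m}(x)\le
\sum_{m\in S}b^r_{k+1,m}(x)+\eps_k\|x\|$ {\it for}
$S\subset\{m\mid\kappa(m)>k+1\}$.
\end{itemize}

{\it Proof}. Put $r_0=1/2$, and suppose that the parameters with indices
at most $k$ are chosen. None of the choices below depends on $(q_m)$ or
on $x$. Write $I=I_{k+1}$, $d=d_k$, and $s=k+2+d_{k+1}$.

Let $\widetilde F_\zeta$ be defined as $F_{k,\zeta}$, except that the
variables $t_m$, $m\in I$, are retained. Put
$\widetilde\nu^{\,r}(F)=\int|\widetilde F_{r\omega}|_{d_{k+1}}d\omega$.
Monomials deleted by $\Pi_s$ have degree greater than $d_{k+1}$ in the
variables with indices greater than $k+1$, so they affect none of the
truncated norms below. By (3.4), there is $C\ge1$, depending only on
$k$, such that
$$
|\Pi_sL_lx|\le C\|x\|,\qquad|\Pi_s\rho_{i,l}(x)|\le C\|x\|
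\qquad(l=k,k+1;\ i\le k+2),\eqno(3.6)
$$
and the monomials of $\Pi_s\rho_{i,k}(x)$ containing a variable of class
$k+1$ have total unweighted norm at most $C\|x\|/M_{k+1}$.

In (a) we choose $M_{k+1}$; in (b), $\theta_{k+1}$ and $r_{k+1}$; in
(c), $K_{k+1}$.

\medskip
(a) Let $\delta>0$ and $m\in I$. By (3.5), there are
$i(m)\in\{a,\dots,k+1\}$ and a point $\zeta_0$, $|\zeta_0|=r_k$, such
that the polynomials $Q_m(\zeta)=\rho_{i(m),k}(q_m)_{k,\zeta}$ satisfy
$|Q_m(\zeta_0)|_d\ge1/((k+1)K_k)$. Also $|Q_m(\zeta)|_{2d}\le C$
throughout the closed disk. For $(1+r_k)/2\le r\le1$, the Poisson kernel
at $\zeta_0/r$ is at least $(1-r_k)/4$. Subharmonicity gives
$$
\int_\Gamma\log\frac C{|Q_m(r\omega)|_d}\,d\omega
\le\frac{4\log(C(k+1)K_k)}{1-r_k}.
$$
Hence there is $\eta>0$, independent of $m$ and $r$, such that
$|Q_m(r\omega)|_d\ge\eta$ outside a set of measure at most $\delta$.

Put $B_m(\zeta)=B_{k,m}(x)_{k,\zeta}$, and let $i=i(m)$. Since $i\ge a$,
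formula (3.3) for $q_m$ shows that
$\rho_{i,k+1}(q_m)_{k,\zeta}=Q_m(\zeta)$. Now apply (3.3) to $x$, and
let $F=\rho_{i,k+1}(x)-\rho_{i,k}(x)$. The terms of
$\widetilde F_\zeta$ that contain $t_m$ to the first power and no other
variable of class $k+1$ add up to $at_mB_m(\zeta)Q_m(\zeta)$. Distinct
$m$ give disjoint sets of monomials, and $d_{k+1}=2d+1$. Therefore
$$
\sum_{m\in I,\ i(m)=i}\int_\Gamma|B_m(r\omega)Q_m(r\omega)|_{2d}\,d\omega
\le\widetilde\nu^{\,r}(\rho_{i,k+1}(x))+\frac{C\|x\|}{M_{k+1}}.
$$
Apply Lemma~3.2 at the points where $|Q_m(r\omega)|_d\ge\eta$. At the
other points, and in the error term of that lemma, use
$|B_m(\zeta)|_{2d}\le|\Pi_sB_{k,m}(x)|$. The sum of these bounds over
$m$ is at most $C\|x\|$. With $M_{k+1}\ge(k+1)C'/\delta$, we obtain
$$
\sum_{m\in I}\nu_k^r(B_{k,m}(x))\le
C'\sum_{i=a}^{k+1}\widetilde\nu^{\,r}(\rho_{i,k+1}(x))+3\delta C\|x\|.
\eqno(3.7)
$$

\medskip
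(b) Let $\delta'>0$. The powers of $\theta_1,\dots,\theta_k$ are bounded
in $A^+$, since their spectral radii are at most $1/2$. So substituting
these functions increases the $l_1$-norm of the coefficients by at most
a fixed factor. Expand $\widetilde F_z$ in the variables $t_m$ with
$m>k+1$. Apply Lemma~3.3 to each coefficient of a monomial of degree at
most $d_{k+1}$, regarded as a polynomial in $t_{k+1}$ over $A^+$. We get
$\theta_{k+1}$, a radius $r_{k+1}\in[(1+r_k)/2,1)$, and $C''$ such that
$$
\widetilde\nu^{\,r}(F)\le C''\nu^r_{k+1}(F)+\delta'|\Pi_sF|
\qquad(F\in\mathcal R,\ r_{k+1}\le r\le1).\eqno(3.8)
$$

\medskip
(c) Setting the variables of class $k+1$ equal to zero in (3.3) and
(3.2), we find that
$$
\nu_k^r(\rho_{i,k}(x))\le\widetilde\nu^{\,r}(\rho_{i,k+1}(x))
+a\mathbf 1_{i<a}\sum_{m\in I}\nu_k^r(B_{k,m}(x)),\eqno(3.9)
$$
$$
\nu_k^r(B_{k,m}(x))\le\widetilde\nu^{\,r}(B_{k+1,m}(x))
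\qquad(\kappa(m)>k+1).\eqno(3.10)
$$
When (3.9) is summed over $j\le i\le k+1$, its last term occurs only if
$a>j$. In that case (3.7) involves only indices $i\ge j$, as (ii)
requires.

Thus (3.6)--(3.10) give inequalities of the forms (i)--(iii). The
coefficient of the first term on the right is $C'''/K_{k+1}$, where
$C'''$ does not depend on $K_{k+1}$. The error is at most
$(\delta+(1+C')\delta')\|x\|$ times a constant depending only on $k$ and
$K_k$. It remains to take $\delta$ small, then $\delta'$ small, and then
$K_{k+1}$ large. \qed

\medskip
{\it Proof of Theorem 3.1}. Fix the parameters of Lemma~3.4, and write
$p_{j,k}=p^{r_k}_{j,k}$ and $b_{k,m}=b^{r_k}_{k,m}$. In (a) we choose the
$q_m$; in (b) we define $X$; in (c) we prove that an orbit does not tend
to zero; in (d), that all nonzero vectors are cyclic.

\medskip
(a) Along each class, list all vectors of the unit ball of $\F$ with
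coefficients in $\mathbb Q+i\mathbb Q$, each infinitely often. Define
$q_m$ by recursion on $m$. It is the vector listed at $m$ if that vector
satisfies (3.1) and (3.5), and it is $e_0$ otherwise. This makes sense:
on $\mathcal Re_0+\dots+\mathcal Re_{m-1}$, the maps $L_k$ depend only
on $q_1,\dots,q_{m-1}$. Since $e_0$ always satisfies both conditions,
the sequence is admissible.

Extend the seminorms and the inequalities of Lemma~3.4 by continuity to
the completion $\overline\F$. If $a_m=j$ on $I_{k+1}$, our choice ensures
that
$$
x\in\overline\F,\quad\|x\|<1,\quad p_{j,k}(x)>1
\quad\Longrightarrow\quad
\inf_{m\in I_{k+1}}\|x-q_m\|=0.\eqno(3.11)
$$

\medskip
(b) By (ii) and monotonicity in $r$, we have
$p_{j,k}(x)\le\frac12p_{j,k+1}(x)+\eps_k\|x\|$. Iterating, we see that
for each $j$ and $x$ there are just two possibilities:
$$
p_{j,k}(x)\to\infty\ \ (k\to\infty),\qquad\text{or}\qquad
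p_{j,k}(x)\le2\eps_k\|x\|\ \text{ for all }k.\eqno(3.12)
$$
Let $N_j$ be the set of $x$ for which the second holds. It is closed. It
is linear, being the set where $\sup_kp_{j,k}<\infty$. It is invariant
under multiplication by $z$ and by the $t_m$, which do not increase the
seminorms.

We claim that $N_j$ does not depend on $j$. Clearly,
$N_j\subset N_{j+1}$. Let $x\in N_{j+1}$, let $S$ be a finite set of
indices $m$ with $a_m=j+1$, and put
$\sigma_k=\sum_{m\in S,\ \kappa(m)>k}b_{k,m}(x)$. By (i), (iii), and
monotonicity in $r$,
$$
\sigma_k\le\sigma_{k+1}+p_{j+1,k+1}(x)+2\eps_k\|x\|
\le\sigma_{k+1}+3\eps_k\|x\|.
$$
As $\sigma_k=0$ for large $k$, we get $\sigma_k\le6\eps_k\|x\|$ for all
$k$ and $S$. On $\F$, the difference $\rho_{j,k}-\rho_{j+1,k}$ is $j+1$
times the sum of the $B_{k,m}$ with $\kappa(m)>k$ and $a_m=j+1$. Hence,
by continuity, for $k\ge j$,
$$
p_{j,k}(x)\le2p_{j+1,k}(x)
+(j+1)\sum_{\kappa(m)>k,\ a_m=j+1}b_{k,m}(x).
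$$
The right side is bounded in $k$, so $x\in N_j$.

Denote the common subspace by $N$. Put $X=\overline\F/N$, and let $T$ be
multiplication by $z$; it is a contraction. Since $L_k$ annihilates
$t_mq_m-e_0-e_m/a_m$ for $k\ge\kappa(m)$, we have
$$
t_m[q_m]=[e_0]+[e_m]/a_m\quad\text{in }X.\eqno(3.13)
$$
Likewise, $p_{1,k}((t_m-\theta_m(z))x)=0$ for $k\ge m$. So $t_m$ acts on
$X$ as $\theta_m(T)$, and $\|\theta_m(T)\|\le M_{\kappa(m)}$. For a
nonzero polynomial $P$,
$$
p_{1,k}(P(z)e_0)=(k+1)K_k\int_\Gamma|P(r_k\omega)|\,d\omega\to\infty .
$$
Thus $\dim X=\infty$.

\medskip
(c) Let $y\in N$ and $r_0\le r<1$. Put $s_k=\max(r,r_k)$. By (ii) and
monotonicity,
$p^{s_k}_{1,k}(y)\le p^{s_{k+1}}_{1,k+1}(y)+\eps_k\|y\|$. For large $k$
we have $s_k=r_k$, and so $p^{s_k}_{1,k}(y)\to0$. It follows that
$$
p^r_{1,0}(y)\le\sum_{k\ge0}\eps_k\|y\|=\|y\|/4.
$$
By definition, $p^r_{1,0}\le\|\cdot\|$ and $p^r_{1,0}(z^ne_0)=r^n$.
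Therefore
$$
r^n\le\|z^ne_0-y\|+\tfrac14\|y\|\le\tfrac54\|z^ne_0-y\|+\tfrac14 .
$$
Letting $r\to1$, we conclude that $\|T^n[e_0]\|\ge3/5$ for all $n$.

\medskip
(d) Let $Z\ne0$ be an invariant subspace of $T$. It is invariant under
every $t_m=\theta_m(T)$. Take $x\in\overline\F\setminus N$ with
$[x]\in Z$ and $\|x\|<1$, and fix $j$. By (b),
$p_{j,k}(x)\to\infty$. Choose $k$ such that $a_m=j$ on $I_{k+1}$ and
$p_{j,k}(x)>1$. For $m\in I_{k+1}$, formula (3.13) gives
$$
\|t_m[x]-[e_0]\|\le M_{k+1}\|x-q_m\|+1/j .
$$
By (3.11), the distance from $[e_0]$ to $Z$ is at most $1/j$. Since $j$
is arbitrary, $[e_0]\in Z$. By (3.1), (3.13), and induction, all $[e_m]$
lie in $Z$. So $Z=X$.

In particular, $X_0$ is $0$ or $X$, and (c) excludes the latter. As $T$
is a contraction, $\inf_n\|T^nx\|>0$ for every nonzero $x\in X$. \qed

\medskip
{\bf Remark}. By Theorem~2.2, the adjoint of this operator has a
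nontrivial hyperinvariant subspace, and none of its trajectories decays.
Thus the theorem for reflexive spaces fails in general only in the
classical case (b) of its proof.

\end{document}
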